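\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\et}{\mathrm{et}}

\begin{document}
\title{On the monodromy criterion for good reduction of $K(\pi,1)$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textsc{Abstract -} \begin{small}
We prove that, in residue characteristic zero, a smooth projective $K(\pi,1)$ surface has potentially good reduction if and only if the outer monodromy on its fundamental group is finite. This holds in both the \'etale and the topological setting. We deduce an extension theorem for families of such surfaces.
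\end{small}

\section{Introduction}

We begin with the classical criteria for good reduction. Let $K$ be a discretely valued field with inertia group $I_K$, and let $\ell$ be a prime different from the residue characteristic. By the criterion of N\'eron, Ogg and Shafarevich \cite{ST68}, an abelian variety over $K$ has good reduction if and only if $I_K$ acts trivially on its $\ell$-adic Tate module. For a curve $X$ of genus at least $2$ cohomology does not suffice, and one uses the homotopy exact sequence
$$1\rightarrow \pi_1^{\et}(X_{\overline K})\rightarrow \pi_1^{\et}(X)\rightarrow \mathrm{Gal}(\overline K/K)\rightarrow 1 .$$
This sequence exists for every geometrically connected variety, and it defines an outer action
\begin{equation}\label{outer}
I_K\longrightarrow \Out(\pi_1^{\et}(X_{\overline K})).
\end{equation}
Oda \cite{Oda95} proved that the curve has good reduction if and only if the induced outer action on the pro-$\ell$ quotient is trivial. Andreatta, Iovita and Kim \cite{AIK15} proved a $p$-adic version.

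In the topological setting, let $C$ be a smooth complex algebraic curve, let $0\in C$, and let $X\rightarrow C\setminus\{0\}$ be a smooth projective morphism with connected fiber $F$. If $X^*$ is the part of $X$ over a small punctured disk, the exact sequence
\begin{equation}\label{HES}
1\rightarrow \pi_1(F)\rightarrow \pi_1(X^*)\rightarrow \Z\rightarrow 1
\end{equation}
defines an element of $\Out(\pi_1(F))$, which we call the monodromy. Di Proietto and Shiho \cite{DPS} constructed a log de Rham counterpart of \eqref{HES} and of the monodromy, with a view to the criterion of \cite{AIK15}.

Our question is for which varieties the monodromy detects good reduction. Abelian varieties and curves of positive genus are $K(\pi,1)$ spaces, and this is the natural class in which to expect such a criterion. To our knowledge, the only further case treated so far is that of polycurves, i.e.\ iterated smooth fibrations in curves, which Nagamachi \cite{Nag16}, \cite{Nag18} reduces to the case of curves by means of the fibrations. In a related direction, Rollenske \cite{Rol10} determined the stable degenerations of certain Kodaira fibrations.

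We prove the criterion for all $K(\pi,1)$ surfaces in residue characteristic zero. A variety is an \'etale $K(\pi,1)$ if its cohomology with finite locally constant coefficients is that of its fundamental group. Good reduction means the existence of a smooth projective model.

\begin{teo}\label{main-et}
Let $K$ be a discretely valued field of residue characteristic $0$, and let $X$ be a smooth projective surface over $K$ such that $X_{\overline K}$ is a connected \'etale $K(\pi,1)$. Then $X$ has potentially good reduction if and only if \eqref{outer} has finite image. If $X$ is of general type, it has good reduction if and only if \eqref{outer} is trivial.
\end{teo}

The topological statement concerns aspherical surfaces, i.e.\ those with contractible universal cover. It needs no hypothesis on the fundamental group, not even residual finiteness.

\begin{teo}\label{main-top}
Let $X\rightarrow C\setminus\{0\}$ be as above, with $F$ an aspherical surface. Then $X$ has potentially good reduction at $0$ if and only if the monodromy has finite order in $\Out(\pi_1(F))$. If $F$ is of general type, $X$ has good reduction at $0$ if and only if the monodromy is trivial.
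\end{teo}

Over a base of any dimension we obtain the following result. Its analogue for curves is due to Stix \cite{Sti05}.

\begin{teo}\label{extension}
Let $W$ be a smooth connected complex variety and $U\subset W$ a dense open subset. A smooth projective family over $U$ whose fiber $F$ is an aspherical surface of general type extends to a smooth projective family over $W$ if and only if $\pi_1(U)\rightarrow\Out(\pi_1(F))$ factors through $\pi_1(W)$.
\end{teo}

We draw three consequences for aspherical surfaces of general type. Their singular stable limits are never normal (corollary \ref{normal}). A family of them with finite global monodromy is isotrivial (corollary \ref{isotrivial}). Finally, the criterion holds in every dimension for iterated fibrations in such surfaces and in hyperbolic curves (corollary \ref{towers}). We do not treat positive residue characteristic, nor arbitrary $K(\pi,1)$ varieties of dimension at least $3$.

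The paper is organized in the following way. In the second section we fix suitable models of a degeneration. In the third section we show that trivial monodromy forces the vanishing loops to be trivial. The tools are a Nielsen-theoretic form of A'Campo's Lefschetz number formula \cite{AC75} and the logarithmic Bogomolov--Miyaoka--Yau inequality. Some component $S$ of the special fiber then has nonzero degree over the nearby fiber. In the fourth section we bound the Euler characteristic of $S$ from below, using $L^2$ methods which go back to Gromov \cite{Gro89} and to Arapura, Bressler and Ramachandran \cite{ABR92}. In the fifth section we deduce that $S$ is the whole special fiber. The last section contains the proofs of the three theorems and of the corollaries.

\section{$K(\pi,1)$ surfaces and their models}

Until the last section we work over $\C$. We write $e$ for the topological Euler characteristic and $\int(-)\,de$ for the integral of a constructible function with respect to it.

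We treat two cases simultaneously. In the \emph{discrete case} we put $\Lambda=\Z$ and $\Pi(A)=\pi_1(A)$ for a connected space $A$. In the \emph{profinite case} we put $\Lambda=\widehat\Z$ and let $\Pi(A)$ be the profinite completion of $\pi_1(A)$; the index of a subgroup then means the index of its closure. In both cases $\Lambda$ and $\Lambda/\Z$ are torsion free.

\begin{defi}
Let $F$ be a smooth connected projective surface and put $\Pi=\Pi(F)$. In the discrete case we call $F$ a $K(\pi,1)$ surface if it is aspherical. In the profinite case we do so if $H^*(\Pi,L)\rightarrow H^*(F,L)$ is an isomorphism for every finite continuous $\Pi$-module $L$.
\end{defi}

The property passes to finite \'etale covers, and it gives $H^*(F,\Lambda)=H^*(\Pi,\Lambda)$. So a homomorphism $\rho:\pi_1(A)\rightarrow\Pi$ induces a ring homomorphism $\rho^*:H^*(F,\Lambda)\rightarrow H^*(A,\Lambda)$. When $A$ is a closed oriented $4$-manifold, this defines a degree $\deg\rho\in\Lambda$.

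The next lemma is classical in the discrete case, where (ii) is due to Gottlieb and Borel.

\begin{lemma}\label{basic}
Let $F$ be a $K(\pi,1)$ surface.
\begin{itemize}
\item[(i)] The group $\Pi$ is infinite and torsion free, and $F$ contains no rational curve.
\item[(ii)] If $F$ is of general type, then $K_F$ is ample, $e(F)>0$, the center of $\Pi$ is trivial, and $\mathrm{Aut}(F)\rightarrow\Out(\Pi)$ is injective.
\end{itemize}
\end{lemma}

\begin{proof}
The group $\Pi$ has cohomological dimension $4$. An ample class comes from $H^2(\Pi,\Lambda)$, so its pullback by any morphism $\mathbb{P}^1\rightarrow F$ vanishes. This proves (i). For $F$ of general type it follows that $K_F$ is ample, and $3e(F)\geq K_F^2>0$.

In the discrete case the center is trivial because $e(F)\neq0$ \cite{Got65}. In the profinite case, a central element acts trivially on the cohomology of each finite Galois cover $F'$, since this is the cohomology of a subgroup of $\Pi$. Its Lefschetz number is $e(F')\neq0$, so it is the trivial deck transformation of every $F'$.

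The group $\mathrm{Aut}(F)$ is finite. Suppose that $\sigma\in\mathrm{Aut}(F)$ has prime order $m$ and is trivial in $\Out(\Pi)$. Conjugation maps the orbifold fundamental group of $F/\sigma$ to $\mathrm{Inn}(\Pi)=\Pi$. This map kills the torsion, so it factors through $\pi_1(F/\sigma)$. Hence $H^4(F/\sigma,\Lambda)\rightarrow H^4(F,\Lambda)$ is surjective, which is absurd because $F\rightarrow F/\sigma$ has degree $m$.
\end{proof}

From here to the end of section \ref{sec:smooth}, $X\rightarrow C\setminus\{0\}$ is a smooth projective family whose fiber $F$ is a $K(\pi,1)$ surface of general type. The subscript $0$ denotes the fiber over $0$. For a component $A$ of a special fiber, $A^\circ$ is the set of points of $A$ lying on no other component.

\begin{prop}\label{models}
After a finite base change there are normal projective models of $X$ and morphisms of models $\cX\xrightarrow{q}\cZ\rightarrow\cY$, with composite $p$, which have the following properties.
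\begin{itemize}
\item[(i)] $\cX$ is smooth and $\cX_0=\sum_{i\in I}S_i$ is a reduced simple normal crossing divisor.
\item[(ii)] $\cY$ has canonical singularities, $K_{\cY}$ is relatively ample, $\cY_0$ is semi-log canonical, and $\cZ\rightarrow\cY$ is crepant.
\item[(iii)] The components of $\cZ_0$ are $Z_j=q(S_j)$ for $j$ in a subset $J\subset I$. The map $q$ is an isomorphism outside $\Sing\,\cZ_0$, and $q^{-1}(\Sing\,\cZ_0)=\bigcup_{i\notin J}S_i$.
\item[(iv)] $Z_j^\circ$ has only quotient singularities, and $3e(Z_j^\circ)\geq K_{\cZ}^2\cdot Z_j\geq0$.
\item[(v)] If $z\in\cZ_0$ lies on at least two components and $N$ is a small regular neighborhood of $z$ in $\cZ$, then $N\setminus\cZ_0$ has the homotopy type of a torus of dimension at least $2$.
\end{itemize}
\end{prop}

\begin{proof}
Take a semistable model \cite{KKMS}. Let $\cZ$ be a minimal model of it \cite[theorem 5.7]{Kaw94} and let $\cY$ be the canonical model. Then (ii) holds \cite[chapter 7]{KM98}. By \cite[theorems 4.1, 4.4 and corollary 4.3]{Kaw94}, $Z_j^\circ$ has quotient singularities, and at the other points of $\cZ_0$ the family is analytically $t=xyz$ on $\C^3$, or $t=xy$ on a cyclic quotient $\frac1r(a,-a,1)$ of $\C^3$ with $(a,r)=1$. This gives (v).

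Let $B_j$ be the reduced divisor $Z_j\setminus Z_j^\circ$. The pair $(Z_j,B_j)$ is log canonical and $K_{Z_j}+B_j=K_{\cZ}|_{Z_j}$ is semiample. For such a pair \cite[theorem 0.1]{Lan03} gives $(K_{Z_j}+B_j)^2\leq 3e_{\mathrm{orb}}(Z_j,B_j)$. Here $e_{\mathrm{orb}}(Z_j,B_j)=e(Z_j^\circ)-\sum_z(1-1/|G_z|)$, where the $G_z$ are the local fundamental groups of the singular points of $Z_j^\circ$. This proves (iv).

Now resolve $\cZ$, without changing it outside $\Sing\,\cZ_0$, so that the preimage of $\Sing\,\cZ_0$ is a divisor and the special fiber has simple normal crossing support. The toroidal semistable reduction of \cite{KKMS} gives $\cX$, and it does not modify the locus which is already smooth over the base. Properties (ii), (iv) and (v) are preserved by this last base change.
\end{proof}

We call $S_i$ \emph{essential} if it is not $p$-exceptional. Equivalently, $i\in J$ and $K_{\cZ}^2\cdot Z_i>0$. We restrict the models to a small disk around $0$, so that $\cX$ retracts onto $\cX_0$ and $\cX\setminus\cX_0=X^*$.

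We use A'Campo's description of the nearby fiber \cite{AC75}. There are a collapsing map $r:F\rightarrow\cX_0$ and a monodromy homeomorphism $T$ of $F$ with $r\circ T=r$, of the following form. Over a point lying exactly on the components $S_i$ with $i\in I'$, the fiber of $r$ is
$$\Big\{(\theta_i,u_i)_{i\in I'} \ \Big|\ \theta_i\in\C,\ |\theta_i|=1,\ \prod\theta_i=1,\ u_i\geq0,\ \sum u_i=1\Big\},$$
where $\theta_i$ is the normal direction to $S_i$. The map $T$ multiplies $\theta_i$ by $\exp(2\pi\sqrt{-1}\,u_i)$.

For a closed algebraic subset $A\subset\cX_0$ put $F_A=r^{-1}(A)$. If $N$ is a regular neighborhood of $A$ in $\cX$, the mapping torus of $T|F_A$ is homotopy equivalent to $N\setminus\cX_0$ over the circle. When $A$ is the fiber of $q$ or of $p$ over a point, $F_A$ is homotopy equivalent to the Milnor fiber at that point. Since tori have Euler characteristic zero,
\begin{equation}\label{acampo}
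e(F_A)=\sum_{i\in I}e(A\cap S_i^\circ).
\end{equation}
For $z\in\cZ_0$ we write $F_z$ for $F_{q^{-1}(z)}$.

\begin{lemma}\label{milnor}
If $z\in Z_j^\circ$, then $\pi_1(F_z)$ is finite and $e(F_z)\geq1$, with equality for all but finitely many $z$. For any other $z\in\cZ_0$, the space $F_z$ is homotopy equivalent to a torus of positive dimension and $T|F_z$ is homotopic to the identity.
\end{lemma}

\begin{proof}
The Milnor fiber of a normal surface singularity is a Stein surface bounded by the link. So it has the homotopy type of a $2$-complex, and its fundamental group is a quotient of that of the link. The first assertion now follows from proposition \ref{models} (iv), and the second from (v).
\end{proof}

\section{Triviality of the vanishing loops}

In this section and the next two we suppose that the monodromy is trivial in $\Out(\Pi)$. Since \eqref{HES} splits, the natural map $\pi_1(F)\rightarrow\Pi$ then extends to a homomorphism
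$$\rho:\pi_1(X^*)\longrightarrow\Pi .$$
Let $g_i\in\Pi$ be the image of a small loop around $S_i$. It is well defined up to conjugacy.

\begin{prop}\label{factor}
The homomorphism $\rho$ factors through $\pi_1(\cY)$, hence through $\pi_1(\cX)$. The natural map $\Pi\rightarrow\Pi(\cX_0)$ is an isomorphism.
\end{prop}

\begin{proof}
For a closed algebraic subset $A\subset\cX_0$ put
$$\nu(A)=\sum_{g_i\neq1}e(A\cap S_i^\circ).$$
By lemma \ref{nielsen} below, $\nu(\cX_0)=0$, and $\nu(q^{-1}(z))=0$ if $z$ lies on at least two components of $\cZ_0$.

Let $z\in Z_j^\circ$. Since $\Pi$ is torsion free, $\rho$ kills the finite group $\pi_1(F_z)$. The loops around the components meeting $q^{-1}(z)$ all have degree $1$ over the punctured disk, so they differ by elements of $\pi_1(F_z)$. Their images $g_i$ are therefore conjugate to $g_j$. By \eqref{acampo}, $\nu(q^{-1}(z))$ equals $e(F_z)$ if $g_j\neq1$, and is zero otherwise. Hence
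$$0=\int_{\cZ_0}\nu(q^{-1}(z))\,de\ \geq\sum_{j\in J,\ g_j\neq1}e(Z_j^\circ)\ \geq\ \frac13\sum_{j\in J,\ g_j\neq1}K_{\cZ}^2\cdot Z_j .$$
So $g_j=1$ for every essential component, and $\rho$ factors through the fundamental group of the smooth locus $\cY_{\mathrm{reg}}$.

By \cite[theorem 1]{Bra21}, the smooth locus of a small neighborhood of a klt singularity has finite fundamental group. Thus the covering of $\cY_{\mathrm{reg}}$ defined by $\rho$ is trivial near each point of $\cY$, and it extends to a covering of $\cY$. This proves the first assertion and the injectivity of $\Pi\rightarrow\Pi(\cX_0)$. Surjectivity holds because $\pi_1(X^*)$ surjects onto $\pi_1(\cX)$ and is generated by $\pi_1(F)$ and a loop around one $S_i$.
\end{proof}

\begin{lemma}\label{nielsen}
We have $\nu(A)=0$ if $A=\cX_0$, or if $A=q^{-1}(z)$ with $z$ on at least two components of $\cZ_0$.
\end{lemma}

\begin{proof}
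In the discrete case put $G=\Pi$. In the profinite case let $G=\Pi/\Pi'$ be a finite quotient in which every nontrivial $g_i$ stays nontrivial. The $G$-covering of $X^*$ defined by $\rho$ gives a $G$-covering $\widetilde F\rightarrow F$ and a $G$-equivariant lift $\widetilde T$ of $T$.

The cellular chains of the preimage of $F_A$ form a finite complex of free $\Z[G]$-modules. Let $\lambda(A)$ be the coefficient of $1\in G$ in the alternating sum of the traces of $\widetilde T$ on it. This number is invariant under equivariant homotopies and homotopy equivalences. By the Reidemeister--Wecken trace formula \cite{Geo02}, it is the fixed point index of the set of fixed points of $T|F_A$ over which $\widetilde T$ is the identity.

The fixed set of $T|F_A$ is the disjoint union of the sets $\{u_i=1\}$. Each is a deformation retract of its $T$-stable neighborhood $\{u_i\geq 2/3\}$, which contains no other fixed point. So its index is its Euler characteristic, which is $e(A\cap S_i^\circ)$. Over this set $\widetilde T$ acts by a conjugate of $g_i$. Therefore $\lambda(A)=\sum_{g_i=1}e(A\cap S_i^\circ)$, and by \eqref{acampo} we have to show that $\lambda(A)=e(F_A)$.

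If $A=q^{-1}(z)$, lemma \ref{milnor} allows us to replace $T|F_A$ by a translation of a torus without fixed points. So both numbers vanish.

Let $A=\cX_0$. In the discrete case $\widetilde F$ is a contractible free $G$-complex. Hence $\widetilde T$ is equivariantly homotopic to the identity, and $\lambda(A)=e(F)$. In the profinite case $\rho$ maps the fundamental group of the mapping torus of $\widetilde T$ to $\Pi'=\Pi(\widetilde F)$. So $\widetilde T$ induces an inner automorphism of $\Pi'$, and acts trivially on $H^*(\widetilde F,\Lambda)$. Its Lefschetz number $|G|\,\lambda(A)$ is then $e(\widetilde F)=|G|\,e(F)$.
\end{proof}

\section{The Euler characteristic of the main component}

Let $d_i\in\Lambda$ be the degree of $\rho:\pi_1(S_i)\rightarrow\Pi$. Since $[F]=\sum[S_i]$ in $H_4(\cX,\Z)$, we have $\sum d_i=1$. Choose a component $S=S_1$ whose degree $d$ is nonzero, and positive in the discrete case. It is essential, because $\rho|\pi_1(S)$ factors through $\pi_1(p(S))$ by proposition \ref{factor}.

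Let $\Gamma=\rho(\pi_1(S))$, regarded as a discrete group. It is nontrivial and torsion free, hence infinite. Let $\widetilde S\rightarrow S$ be the corresponding $\Gamma$-covering, with the pullback of a K\"ahler form $\omega$. Let $\cH^k=\bigoplus\cH^{a,b}$ be the space of $L^2$ harmonic $k$-forms on $\widetilde S$, and let $b_k^{(2)}$ be its $\Gamma$-dimension; see \cite{Luc02} for the general theory.

We have $\cH^0=0$ because $\widetilde S$ has infinite volume. The trace of a form in $\cH^{1,1}$ lies in $\cH^0$, so such a form is primitive. Thus
\begin{equation}\label{hodge}
\int_{\widetilde S} h\wedge h<0\quad\text{for every nonzero real }h\in\cH^{1,1}.
\end{equation}
The integral of the product of two closed $L^2$ $2$-forms depends only on their harmonic projections. In particular a compact curve in $\widetilde S$ has a class in $\cH^{1,1}$, and these classes compute intersection numbers.

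\begin{prop}\label{inequality}
The group $\Gamma$ has finite index in $\Pi$. If $E_1,\dots,E_m$ are distinct irreducible curves on $S$ such that $\rho$ is trivial on each $\pi_1(E_k)$, then $e(S)\geq e(F)+m$.
\end{prop}

\begin{proof}
By lemma \ref{b1} below and Poincar\'e duality, $e(S)=b_2^{(2)}$. The lifts of the $E_k$ to $\widetilde S$ are compact curves. Their intersection numbers form an $m\times m$ matrix $Q$ over $\Z[\Gamma]$, which acts on $\ell^2(\Gamma)^m$ as a self-adjoint operator. We have $Q\leq0$ by \eqref{hodge}, and distinct curves have nonnegative intersection.

We claim that $Q$ is injective. Let $x$ be a real vector in the kernel and let $|x|$ be the vector of absolute values. Then $\langle Q|x|,|x|\rangle\geq\langle Qx,x\rangle=0$, so $Q|x|=0$. Hence, if $x$ vanishes at one lifted curve, it vanishes at all those which meet it. So on a connected component of the union of the lifted curves, the kernel is either zero or spanned by a positive vector. Such a vector is invariant under the stabilizer of the component and is square summable. The stabilizer is then finite, so the component consists of finitely many curves. This contradicts lemma \ref{negative} below, and the claim follows. In particular the classes of the lifted curves span a subspace of $\Gamma$-dimension $m$.

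In the discrete case, $\rho$ is induced by a map $S\rightarrow F$ of nonzero degree. It lifts to the covering $F'$ of $F$ with fundamental group $\Gamma$, which must therefore be finite. By Poincar\'e duality $S\rightarrow F'$ is surjective on $L^2$-homology. It kills the classes of the lifted curves, because the universal cover of $F'$ is contractible. Hence
$$e(S)=b_2^{(2)}\geq b_2^{(2)}(F')+m\geq e(F')+m\geq e(F)+m .$$

In the profinite case, take a decreasing sequence of open normal subgroups $\Pi_n\subset\Pi$ with trivial intersection. Let $F^{(n)}\rightarrow F$ and $S^{(n)}\rightarrow S$ be the connected covers given by $\Pi_n$ and $\Gamma\cap\Pi_n$, of degrees $f_n$ and $s_n$. Choose a prime $\ell$ such that $d\neq0$ in $\Q_\ell$. The map $\pi_1(S^{(n)})\rightarrow\Pi_n$ has degree $ds_n/f_n$. So $H^2(F^{(n)},\Q_\ell)$ embeds in $H^2(S^{(n)},\Q_\ell)$ as a nondegenerate subspace, which is orthogonal to the lifts of the $E_k$. If $Q_n$ is the intersection matrix of these lifts, we obtain
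$$b_2(S^{(n)})\geq b_2(F^{(n)})+\mathrm{rank}\,Q_n\geq f_n\,e(F)-2+\mathrm{rank}\,Q_n .$$
L\"uck's approximation theorem \cite{Luc94} says that, for a matrix over $\Z[\Gamma]$, the normalized ranks of its reductions along such a sequence converge to its von Neumann rank. Thus $b_2(S^{(n)})/s_n\rightarrow e(S)$ and $\mathrm{rank}\,Q_n/s_n\rightarrow m$. Since $f_n/s_n=[\Pi:\Gamma\Pi_n]\geq1$ and $e(F)>0$, these indices are bounded and $e(S)\geq e(F)+m$.
\end{proof}

\begin{lemma}\label{negative}
Every nonzero divisor on $\widetilde S$ with compact support has negative self-intersection.
\end{lemma}

\begin{proof}
For effective divisors $P,P'$ without common components we have $(P-P')^2\leq P^2+P'^2$. So it suffices to treat a connected effective divisor $\widetilde P$. Suppose that $\widetilde P^2\geq0$. By \eqref{hodge} its class in $\cH^{1,1}$ vanishes, so $\widetilde P\cdot E=0$ for every compact curve $E$. Any compact irreducible curve meeting the support of $\widetilde P$ is then contained in it. Hence each translate of the support is equal to it or disjoint from it. The stabilizer is finite, so it is trivial. Thus $\widetilde P$ maps isomorphically onto a divisor $P\subset S$ with $P^2=0$, and $\rho$ is trivial on $\pi_1(P)$.

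In the discrete case, $\rho^*$ multiplies the intersection form by $d>0$. So $\rho^*H^2(F,\R)$ contains a positive definite subspace of dimension $2p_g(F)+1$, orthogonal to $P$. We have $p_g(S)\leq h^0(\cX_0,\omega_{\cX_0})=p_g(F)$, the equality holding because $\cX_0$ is Du Bois \cite{DB81}. This subspace is therefore a maximal positive definite subspace of $H^2(S,\R)$. Its orthogonal complement is negative definite, a contradiction.

In the profinite case $\Gamma$ is infinite and residually finite. So $S$ has a connected finite \'etale cover $S'$ in which $P$ lifts to at least three disjoint copies. By the Hodge index theorem their classes are proportional. By \cite[theorem 2.1]{Tot00}, three disjoint connected effective divisors with proportional classes are rational multiples of fibers of a morphism $S'\rightarrow B$ onto a smooth curve, with connected fibers. Then $\rho$ is trivial on a nearby smooth fiber, so $\rho|\pi_1(S')$ factors through the orbifold fundamental group of $B$. Since $\Pi$ is torsion free, it factors through $\pi_1(B)$. Hence it has degree $0$, contrary to $d\neq0$.
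\end{proof}

The proof of the next lemma adapts the argument of \cite{Gro89}, \cite{ABR92} to our covering, which need not be simply connected.

\begin{lemma}\label{b1}
We have $\cH^1=0$.
\end{lemma}

\begin{proof}
A form $\eta\in\cH^{1,0}$ is closed, holomorphic and bounded. So $\tau=\sqrt{-1}\,\eta\wedge\overline\eta$ is a closed real $L^2$ form of type $(1,1)$ with $\tau\wedge\tau=0$. By \eqref{hodge} its harmonic projection vanishes. Hence $\int\tau\wedge\eta'\wedge\overline{\eta'}=0$, i.e.\ $\eta\wedge\eta'=0$, for every $\eta'\in\cH^{1,0}$.

Suppose that $\cH^{1,0}\neq0$. It is infinite dimensional because $\Gamma$ is infinite, so we can choose $\eta,\eta'$ linearly independent. Then $\varphi=\eta'/\eta$ is a nonconstant meromorphic function with $d\varphi\wedge\eta=0$. On the open set where $\varphi$ is a holomorphic submersion we have $\eta=h\,d\varphi$, and $h$ is locally constant on the level curves of $\varphi$ because $\eta$ is closed. By Fubini's theorem,
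$$\int_{\C}\Big(\int_{\varphi^{-1}(w)}|h|^2\,\omega\Big)\sqrt{-1}\,dw\wedge d\overline w=\int_{\widetilde S}\tau\wedge\omega<\infty .$$
So uncountably many irreducible components of level curves have finite area. They are compact, since the area of an analytic curve in a unit ball centered on it has a uniform positive lower bound. The group $H_2(\widetilde S,\Z)$ is countable, so two of them are homologous. These have nonnegative self-intersection, which contradicts lemma \ref{negative}.
\end{proof}

\section{Smoothness of the special fiber}\label{sec:smooth}

In this section we prove that $\cX_0=S$. The letter $R$ denotes a connected component of $\bigcup_{i\neq1}S_i$. We put $D_R=R\cap S$, which is a simple normal crossing curve on $S$, and we denote the arithmetic genus by $p_a$.

\begin{lemma}\label{tree}
The curve $D_R$ is connected. If $p_a(D_R)=0$, then $\Pi(R)=1$ and $b_1(F_R)=b_3(F_R)=0$.
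\end{lemma}

\begin{proof}
The union $R'$ of the components of $\cX_0$ not in $R$ is connected, contains $S$, and meets $R$ along $D_R$. By propositions \ref{factor} and \ref{inequality}, the image of $\pi_1(R')$ has finite index in $\Pi=\Pi(\cX_0)$. If $D_R$ were disconnected, there would be a surjection $\pi_1(\cX_0)\rightarrow\Z$ killing $\pi_1(R')$, which is impossible.

Suppose that $p_a(D_R)=0$. Then $D_R$ is a tree of rational curves, hence simply connected. By van Kampen's theorem $\Pi$ is the free product of $\Pi(R)$ and $\Pi(R')$, taken among profinite groups in the profinite case. The second factor is nontrivial and of finite index, so the first is trivial.

The curve $D_R$ lifts to $\widetilde S$, so it is negative definite by lemma \ref{negative}. The boundary of the compact $4$-manifold $F_R$ is the boundary of a regular neighborhood of $D_R$ in $S$, and is thus a rational homology sphere. By the Mayer--Vietoris sequence, $H_1(F_R,\Q)\rightarrow H_1(F,\Q)$ is injective. It is also zero, because $\pi_1(F_R)\rightarrow\Pi$ factors through $\Pi(R)$. So $b_1(F_R)=0$. The boundary being connected, duality gives $b_3(F_R)=0$.
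\end{proof}

\begin{prop}\label{equality}
For every $R$ we have $e(F_R)=1-p_a(D_R)\geq0$, and $e(F_R)>0$ if $R$ contains an essential component. Moreover, every irreducible curve on $S$ contracted by $p$ lies in some $D_R$.
\end{prop}

\begin{proof}
By proposition \ref{models} (iii) and the connectedness of the fibers of $q$, we have $R=q^{-1}(q(R))$, and $q(R)$ is either a singular point of $Z_1^\circ$ or a union of components of $\cZ_0$. We integrate $e(F_z)$ over $q(R)$, using lemma \ref{milnor}. In the first case $e(F_R)\geq1$. In the second, $e(F_R)\geq\sum_{Z_j\subset q(R)}e(Z_j^\circ)$, which is nonnegative, and positive if $R$ contains an essential component. If $p_a(D_R)=0$, lemma \ref{tree} gives $e(F_R)\geq1$. So in every case
\begin{equation}\label{lower}
e(F_R)\geq1-p_a(D_R).
\end{equation}

Let $m_R$ be the number of rational components of $D_R$. If the components of $D_R$ have genera $\gamma_k$ and there are $\delta$ nodes, then
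$$e(D_R)-m_R=\sum_k(2-2\gamma_k)-\delta-m_R\leq\sum_k(1-\gamma_k)-\delta=1-p_a(D_R).$$
Let $m'$ be the number of irreducible curves on $S$ which are contracted by $p$ and lie in no $D_R$. Proposition \ref{inequality} applies to these curves together with the rational components of the $D_R$. Using \eqref{acampo}, we get
$$\sum_Re(F_R)=e(F)-e(S)+\sum_Re(D_R)\leq\sum_R\big(e(D_R)-m_R\big)-m'\leq\sum_R\big(1-p_a(D_R)\big)-m' .$$
Hence $m'=0$ and \eqref{lower} is an equality for every $R$.
\end{proof}

Next we compare the canonical classes of $\cX$ and $F$. Write
$$K_{\cX}=p^*K_{\cY}+\sum_{i\in I}\beta_iS_i ,$$
where the $\beta_i$ are nonnegative rational numbers, equal to zero for the essential components.

\begin{lemma}\label{c1}
There are $a_i\in\Lambda$, with $a_1=0$, such that $c_1(K_{\cX})=\rho^*c_1(K_F)+\sum a_i[S_i]$ in $H^2(\cX,\Lambda)$.
\end{lemma}

\begin{proof}
The class $\xi=c_1(K_{\cX})-\rho^*c_1(K_F)$ vanishes on $F$. By the Wang sequence, $\xi|X^*$ is the image of a class $\alpha\in H^1(F,\Lambda)$. A loop $\gamma$ in $S^\circ\subset F$ is fixed by $T$, so it sweeps out a torus in $X^*$, on which $\xi$ takes the value $\pm\alpha(\gamma)$. This torus bounds a solid torus in $\cX$, so $\alpha(\gamma)=0$. Such loops generate the subgroup $\Gamma$, which has finite index in $\Pi$. Hence $\alpha=0$ and $\xi|X^*=0$. So $\xi$ is a combination of the $[S_i]$, and we can arrange that $a_1=0$ because $\sum[S_i]=0$.
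\end{proof}

\begin{prop}\label{irreducible}
The component $S$ is the only essential one.
\end{prop}

\begin{proof}
Suppose that $R$ contains an essential component. Then $e(F_R)=1$ and $p_a(D_R)=0$ by proposition \ref{equality}. By lemma \ref{tree}, $\Pi(R)=1$ and $F_R$ has the rational homology of a point.

First we show that $H^1(R,\cO_R)=H^2(R,\cO_R)=0$. As $R$ is Du Bois, the maps $H^k(R,\C)\rightarrow H^k(R,\cO_R)$ are surjective \cite{DB81}. For $k=1$ the source is zero. Let $N$ be a regular neighborhood of $R$ in $\cX$. Then $N\setminus\cX_0$ has the rational homology of a circle, so $H^2(R,\C)=H^2(N,\C)$ is spanned by the classes of the components of $N\cap\cX_0$. These are Chern classes of line bundles, and they vanish in $H^2(R,\cO_R)$.

Let $H$ be a relatively ample divisor on $\cX$, and let $i,k$ run over the components of $R$. The matrix $A=(S_i\cdot S_k\cdot H)$ has nonnegative entries off the diagonal, and it is negative definite by Zariski's lemma. Since $\rho^*c_1(K_F)$ vanishes on $R$, lemma \ref{c1} gives $\sum_iA_{ki}a_i=K_{\cX}\cdot S_k\cdot H\in\Z$. As $\Lambda/\Z$ is torsion free, these $a_i$ are integers. Put $V=\sum_{S_i\subset R}a_iS_i$. The line bundle $\cO(K_{\cX}-V)|_R$ has first Chern class zero in $H^2(R,\Z)\subset H^2(R,\Lambda)$. It is therefore trivial, because $H^1(R,\cO_R)=0$.

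We claim that $V$ is effective. Otherwise let $a<0$ be its smallest coefficient, and put $V'=V-a(R+S)-S$. This divisor is effective, and some component of $R$ is not contained in it. Since $\cO(R+S)|_R$ is trivial,
$$\omega_R=\cO(K_{\cX}+R)|_R\cong\cO(V')|_R$$
has a nonzero section. By Serre duality $H^2(R,\cO_R)\neq0$, a contradiction.

Now put $x_i=a_i-\beta_i$, so that $(Ax)_k=p^*K_{\cY}\cdot S_k\cdot H\geq0$. If $x^+$ is the positive part of $x$, then $0\leq\langle Ax,x^+\rangle\leq\langle Ax^+,x^+\rangle$. Hence $x^+=0$, i.e.\ all $x_i\leq0$. For an essential component $S_k\subset R$ we have $x_k=a_k\geq0$. So $x_k=0$, and $(Ax)_k\leq0$. But $p^*K_{\cY}$ is nef and big on $S_k$, so $(Ax)_k>0$. This contradiction proves the proposition.
\end{proof}

\begin{teo}\label{smooth}
If the monodromy is trivial in $\Out(\Pi)$, then $\cX_0=S$. In particular $\cX$ is a smooth model.
\end{teo}

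\begin{proof}
The class $\sum_{i\neq1}(a_i-\beta_i)[S_i]=c_1(p^*K_{\cY})-\rho^*c_1(K_F)$ in $H^2(\cX,\Lambda\otimes\Q)$ has degree zero on every curve contracted by $p$. By proposition \ref{irreducible} the divisors $S_i$ with $i\neq1$ are $p$-exceptional. By the negativity lemma \cite[lemma 3.39]{KM98} they are linearly independent as functions on such curves. So $\beta_i=a_i$, and all the $\beta_i$ lie in $\Lambda\cap\Q=\Z$. Adjunction gives
\begin{equation}\label{adjunction}
(p|_S)^*K_{\cY_0}=K_S+\sum_{i\neq1}(1-\beta_i)\,S_i|_S ,
\end{equation}
where each coefficient $1-\beta_i$ is now either $1$ or nonpositive.

Let $B_R\subset D_R$ be the union of the curves with coefficient $1$. For a connected component $B$ of $B_R$, formula \eqref{adjunction} and proposition \ref{equality} give
$$0\leq p^*K_{\cY}\cdot B\leq(K_S+B)\cdot B=2p_a(B)-2\leq2p_a(D_R)-2\leq0 .$$
So $p$ contracts $B_R$, and $B_R$ is empty if $p_a(D_R)=0$. A double curve of $\cY_0$ would give a curve with coefficient $1$ in \eqref{adjunction} which is not contracted. Hence the semi-log canonical surface $\cY_0$ is normal.

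Suppose that some $R$ exists. Over a smooth point of $\cY_0$, the crepant map $\cZ\rightarrow\cY$ is an isomorphism, and so is $p$. Thus $p(R)$ is a singular point $y$ of $\cY_0$. The fiber $p^{-1}(y)$ is connected, and it meets $S^\circ$ in a finite set by proposition \ref{equality}. So it equals $R$, and $F_R$ is the Milnor fiber at $y$.

The Milnor fiber of a smoothing of a normal surface singularity has $b_1=0$ \cite{GS83}. Hence $1+b_2(F_R)=1-p_a(D_R)$, so $b_2(F_R)=p_a(D_R)=0$ and $B_R$ is empty. By \eqref{adjunction}, $y$ is then a canonical singularity, i.e.\ a rational double point. Such a point has positive Milnor number, a contradiction.
\end{proof}

\section{The good reduction criterion and its consequences}

Fix the Chern numbers. Smooth surfaces with ample canonical class form a separated Deligne--Mumford stack over $\Q$ with a quasi-projective coarse moduli space $M$ \cite{Gie77}. Let $\overline M$ be a projective compactification of $M$. By lemma \ref{basic}, a $K(\pi,1)$ surface of general type has potentially good reduction if and only if its moduli point in $\overline M$ specializes to a point of $M$. The next lemma removes the base change.

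\begin{lemma}\label{lift}
Let $W$ be a smooth complex variety, or the spectrum of a discrete valuation ring containing $\Q$. Let $X$ be a smooth projective family of $K(\pi,1)$ surfaces of general type over a dense open subset $U\subset W$. Suppose that the moduli map extends to $W\rightarrow M$, and that the outer monodromy is trivial locally around each point of $W$. Then $X$ extends to a smooth projective family over $W$.
\end{lemma}

\begin{proof}
An extension is unique, because the stack is separated and $W$ is normal. So we may work locally for the \'etale topology at a point $w$. Let $F_0$ be the surface corresponding to the image of $w$, and put $G=\mathrm{Aut}(F_0)$. Near $F_0$ the stack has the form $[V/G]$, with $V$ the base of a versal deformation. The family $X$ is given by a $G$-torsor over $U$ with an equivariant map to $V$. Its local outer monodromy is the monodromy of this torsor followed by $G\rightarrow\Out(\Pi(F_0))$. The last map is injective by lemma \ref{basic}, so the torsor is trivial near $w$. We obtain a map $U\rightarrow V$. It extends to $W$, because $V\rightarrow V/G$ is finite and $W$ is normal.
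\end{proof}

\begin{proof}[Proof of theorems \ref{main-et} and \ref{main-top}]
The conditions on the monodromy are necessary, by Ehresmann's theorem and by the specialization theorem for the \'etale fundamental group. We prove that they are sufficient.

Suppose first that the surface is of general type. By lemma \ref{lift} it suffices to show that finite monodromy implies potentially good reduction. For theorem \ref{main-top} this is the discrete case of theorem \ref{smooth}.

For theorem \ref{main-et}, we may replace $K$ by the completion of its maximal unramified extension, and then assume $K=\C((t))$ by the Lefschetz principle. This changes neither \eqref{outer} nor the specialization in $\overline M$. Now $X$ is the pullback of a smooth projective family over a smooth connected complex variety $U$, whose fibers are $K(\pi,1)$ surfaces in the profinite sense. Choose a simple normal crossing compactification $\overline U$ which maps to $\overline M$. The $K$-point of $U$ extends to an arc in $\overline U$. Take a germ of an algebraic curve mapping to $\overline U$, with the same center and the same orders of contact with the boundary components. By Abhyankar's lemma, the inertia groups of the arc and of the curve have conjugate images in $\pi_1^{\et}(U)$. So the family over the curve has monodromy of finite order in $\Out(\Pi)$. By the profinite case of theorem \ref{smooth}, the common center maps into $M$, as required.

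Suppose now that the surface is not of general type. By lemma \ref{basic} and the classification of surfaces, it is abelian, or it has an elliptic fibration all of whose fibers are multiples of smooth curves. So, after a finite base change, $X$ has a finite \'etale cover $X'$ which is an abelian surface or a product of curves of positive genus. The monodromy of $X'$ is again finite, so $X'$ has potentially good reduction by \cite{ST68} and \cite{Oda95}. So does the Galois closure $X''$ of $X'\rightarrow X$, since the residue characteristic is zero. The smooth model of $X''$ has no rational curves in its fibers, so the action of the Galois group extends to it. The fixed locus of a nontrivial element is smooth over the base with empty generic fiber, hence empty. The quotient is a smooth projective model of $X$.
\end{proof}

\begin{proof}[Proof of theorem \ref{extension}]
The condition is clearly necessary, and we assume it. Let $W'\rightarrow W$ be a sequence of blow-ups with smooth centers outside $U$ such that the moduli map extends to $W'\rightarrow\overline M$. Through any point of $W'$ there is a curve meeting $U$. A small loop on a branch of this curve around the point is contractible in $W$, so its monodromy is trivial. By theorem \ref{main-top}, $W'$ maps into $M$. By lemma \ref{lift} the family extends over $W'$.

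Any two points of a fiber of $W'\rightarrow W$ are joined by a chain of rational curves. A smooth family of minimal surfaces of general type over $\mathbb{P}^1$ is isotrivial \cite{Mig95}. So $W'\rightarrow M$ factors through $W$, and we conclude by applying lemma \ref{lift} to $W$.
\end{proof}

\begin{cor}\label{normal}
Let $X\rightarrow C\setminus\{0\}$ be a smooth projective family of aspherical surfaces of general type. If it has a flat projective model with normal special fiber, then it has good reduction. In particular, its stable limit is either smooth or not normal.
\end{cor}

\begin{proof}
The monodromy is represented by a homeomorphism which is the identity outside the Milnor fibers of the finitely many singular points. Each Milnor fiber is obtained from its boundary by attaching cells of dimension at least $2$. So the fundamental group of the complement of the Milnor fibers surjects onto $\pi_1(F)$, and the monodromy is trivial. The assertions follow from theorem \ref{main-top} and the uniqueness of the stable limit.
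\end{proof}

\begin{cor}\label{isotrivial}
A smooth projective family of aspherical surfaces of general type over a connected complex variety $U$ is isotrivial if $\pi_1(U)\rightarrow\Out(\pi_1(F))$ has finite image.
\end{cor}

\begin{proof}
We may assume that $U$ is a smooth curve whose compactification $B$ has positive genus, and that the monodromy is trivial. By theorem \ref{main-top} the family extends to a smooth family $f:X\rightarrow B$. The homomorphism $\pi_1(X)\rightarrow\mathrm{Inn}(\pi_1(F))=\pi_1(F)$ gives an oriented fiber homotopy equivalence $X\rightarrow F\times B$, by which we identify the rational cohomology rings.

The Euler class $c_2(T_{X/B})$ is the restriction to the diagonal of the class of the diagonal in $X\times_BX$. It is thus a fiber homotopy invariant, and equals $c_2(F)$. Higher signatures attached to classes of degree $2$ in the cohomology of the fundamental group are oriented homotopy invariants, by a theorem of Connes, Gromov and Moscovici and of Mathai (see \cite{HS08}). As $X$ is an aspherical $6$-manifold, this gives $p_1(T_{X/B})=p_1(X)=p_1(F)$. Hence $K_{X/B}^2=K_F^2$.

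Write $K_{X/B}=K_F+\alpha+\beta$, with $\alpha\in H^1(F)\otimes H^1(B)$ and $\beta\in H^2(B)$. Comparing K\"unneth components gives $K_F\alpha=0$, so $\alpha=0$ by the hard Lefschetz theorem, and then $\beta=0$. By the Grothendieck--Riemann--Roch theorem, $f_*\omega_{X/B}^{\otimes m}$ has degree zero for all $m\geq2$. For a family which is not isotrivial this degree is positive for some $m\geq2$ \cite{Kol87}.
\end{proof}

The last corollary follows the pattern of Nagamachi's induction \cite{Nag18}, with theorem \ref{extension} as the new input.

\begin{cor}\label{towers}
Let $X=X_n\rightarrow\dots\rightarrow X_1\rightarrow C\setminus\{0\}$ be smooth projective morphisms, each having as fibers either connected curves of genus at least $2$ or aspherical surfaces of general type. Let $F$ be a fiber of the composite. Then $X$ has good reduction at $0$ if and only if the monodromy is trivial in $\Out(\pi_1(F))$.
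\end{cor}

\begin{proof}
We prove sufficiency by induction on $n$, the case $n=0$ being empty. Over the punctured disk all the spaces are aspherical. So the homotopy sequences are short exact, and the fundamental groups of the fibers over $C$ have trivial center. The hypothesis says that $\pi_1(X_n^*)$ has a central element $\tau$ of degree $1$ over the punctured disk. Its image in $\pi_1(X_{n-1}^*)$ is central, so $X_{n-1}$ has a smooth model $W$.

A loop around the special fiber of $W$ is also central of degree $1$, so it is the image of $\tau$. Hence it has trivial outer action on the fundamental group of the fiber of $X_n\rightarrow X_{n-1}$. By theorem \ref{extension}, or by \cite{Sti05} when the fibers are curves, $X_n$ extends to a smooth projective family over $W$.
\end{proof}

\end{document}
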